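\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\title{P\'olya's conjecture for Dirichlet eigenvalues of\\ domains of revolution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the strict Dirichlet P\'olya inequality for large classes of
rotationally invariant domains in every dimension. They include all
convex bodies of revolution, all ellipsoids with two equal axes, all
solids \(\{|z|<R(x)\}\) with \(z\in\R^2\) and an arbitrary profile
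\(R\), round solid tori, and spherical shells. When the axis has
codimension two, the inequality persists for every Aharonov--Bohm flux
along it. Li's theorems on shells and magnetic annuli are the cases in
which the axis is a point, and we also extend the shell theorem to
hyperbolic space. The proof uses neither Bessel functions nor lattice
counting. It treats the angular momentum, increased by \(1/2\), as the
spectral parameter of an operator-valued Zakharov--Shabat system, for
which we establish Lieb--Thirring inequalities with the semiclassical
constant.
\end{abstract}

\section{Introduction and main results}

For a bounded open set \(\Omega\subset\R^d\), let \(N_D(\Omega,\Lambda)\)
be the number of Dirichlet eigenvalues that do not exceed \(\Lambda\),
counted with multiplicity. Put \(L_{0,d}=\omega_d/(2\pi)^d\), where
\(\omega_d\) is the volume of the unit ball. P\'olya \cite{Polya54}
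conjectured that
\begin{equation}\label{eq:polya}
N_D(\Omega,\Lambda)\le L_{0,d}|\Omega|\Lambda^{d/2}\qquad(\Lambda>0).
\end{equation}
By Weyl's law, the constant could not be smaller.

The conjecture holds for tiling domains \cite{Polya61}, and it is
inherited by products from a factor of dimension at least two
\cite{Laptev}. Filonov, Levitin, Polterovich and Sher established it for
balls \cite{FLPSballs}, for planar annuli \cite{FLPSannuli} and for the
Aharonov--Bohm disk \cite{FLPSmagnetic}. Li \cite{Li} proved it for
spherical shells in all dimensions and for Aharonov--Bohm annuli. Tang
and Wang \cite{TW} proved it for all simply connected planar domains.
In dimensions \(d\ge3\), the other examples known to us are obtained
from tiling domains, products, balls and shells by subdivision or small
modifications, or are sufficiently thin; see \cite{FS,HW,JL}.

We consider domains whose spectrum is not given by separation of all
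variables. Let \(d=p+q\) with \(p\ge2\), \(q\ge0\), and write points of
\(\R^d\) as \((z,x)\in\R^p\times\R^q\). A \emph{domain of revolution} is
a nonempty bounded open set \(\Omega\) that is invariant under the
rotations of \(z\). Its \emph{sections} are
\[
\Omega_y=\{x\in\R^q:(z,x)\in\Omega\text{ when }|z|=y\},\qquad y>0.
\]

\begin{theorem}[Domains of revolution]\label{thm:main}
Let \(\Omega\) be a domain of revolution of one of the following types.
\begin{itemize}
\item[(A)] \(q=0\), and \(\Omega=\{r<|z|<R\}\) with \(0<r<R\).
\item[(B)] \(q=1\), and every nonempty section is an interval.
\item[(C)] \(p=2\), \(q\ge1\), and there is \(r\ge0\) such that
\(\Omega_y=\emptyset\) for \(0<y\le r\) and
\(\Omega_{y'}\subset\Omega_y\) for \(r<y<y'\).
\end{itemize}
Then, for every \(\Lambda>0\),
\begin{equation}\label{eq:main}
N_D(\Omega,\Lambda)<L_{0,d}|\Omega|\Lambda^{d/2}.
\end{equation}
Equivalently, \(\lambda_j^D(\Omega)>(j/(L_{0,d}|\Omega|))^{2/d}\) for
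every \(j\ge1\).
\end{theorem}

Type (A) is \cite[Theorem~1.1]{Li}, for which we obtain a new proof.
Types (B) and (C) are infinite-dimensional families, with no assumption
of regularity or thinness. Type (B) includes round solid tori and
hemispherical shells in every dimension \(d\ge3\). Type (C) includes the
sets \(\{|z|<R(x)\}\) and \(\{r<|z|<R(x)\}\), whose sections may have any
topology. In particular it includes \emph{every bounded convex domain in
\(\R^d\), \(d\ge3\), that is invariant under the rotations of a
two-dimensional plane} (Corollary~\ref{cor:convex}). To our knowledge,
\eqref{eq:polya} was open for general spheroids, circular cones and solid
tori in \(\R^3\).

For \(p=2\) and \(\alpha\in\R\), let \(H_\alpha\) be the Friedrichs
extension of
\[
(-i\nabla-\alpha\mathbf A_0)^2,\qquad
\mathbf A_0(z,x)=|z|^{-2}(-z_2,z_1,0),
\]
from \(C_c^\infty(\Omega\setminus\{z=0\})\). Let
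\(N_\alpha(\Omega,\Lambda)\) count its eigenvalues up to and including
\(\Lambda\).

\begin{theorem}[Aharonov--Bohm flux]\label{thm:magnetic}
Let \(p=2\), and let \(\Omega\) be of type \textup{(A)}, \textup{(B)} or
\textup{(C)}. Then
\(N_\alpha(\Omega,\Lambda)<L_{0,d}|\Omega|\Lambda^{d/2}\)
for all \(\alpha\in\R\) and \(\Lambda>0\).
\end{theorem}

The case \(q=0\) is \cite[Theorem~1.2]{Li}. Our argument for shells also
works in negative curvature.

\begin{theorem}[Hyperbolic shells]\label{thm:hyperbolic}
Let \(\Omega\) be the region between two concentric geodesic spheres in
the hyperbolic space of dimension \(d\ge2\) and curvature \(-1\). Then
\[
N_D\bigl(\Omega,\tfrac14(d-1)^2+k^2\bigr)<L_{0,d}|\Omega|k^d\qquad(k>0).
\]
\end{theorem}

This is the shifted P\'olya inequality conjectured by Laptev. Dai and
Zhao \cite{DZ} proved it for geodesic balls.

\subsection{The trace inequalities}

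Fix the energy \(k^2\), put \(t=\log|z|\), and regard the angular order
\(\nu\) as the spectral parameter. An eigenvalue \(-\nu^2\) of the
resulting problem in \((t,x)\) accounts for at most
\(2(\nu+\frac12)^{p-1}/(p-1)!\) eigenvalues of \(\Omega\). The term
\(\frac12\) comes from the discreteness of angular momentum, and it is
the main obstacle to a bound with the Weyl constant.

The Zakharov--Shabat system
\[
f'=\kappa f+Qg,\qquad g'=-\kappa g-Q^*f
\]
absorbs this term. If \(Q=ke^t\), then \(e^{-t/2}f\) solves the radial
equation of order \(\nu=\kappa-\frac12\). We therefore need bounds for
\(\sum\kappa_j^{p-1}\) with the semiclassical constant.
Theorem~\ref{thm:LT} gives them for all \(p\ge2\) and all nonnegative
operator-valued \(Q\). The variable \(x\) is placed in the space on which
\(Q\) acts. With \(K=(k^2+\Delta_x)_+^{1/2}\) and \(P_t\) the projection
onto a section, we use \(Q=e^tK^{1/2}P_tK^{1/2}\) for type (B), and the
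nonsymmetric potential \(Q=e^tKP_t\) for type (C).

\subsection{Related results and organisation}

The bound \(\sum\kappa_j\le\frac14\int|Q|^2\) follows from the classical
trace formula of Zakharov and Shabat \cite{ZS}. Taimanov \cite{Taimanov}
used it to count harmonic spinors on spheres of revolution. The use of
operator-valued trace formulas to add dimensions is due to Laptev and
Weidl \cite{LW}, and the passage to higher moments by integration is due
to Aizenman and Lieb \cite{AL}. Theorem~\ref{thm:LT} combines two trace
formulas on a constant background; they correspond to the first two
conserved quantities of the Gardner equation \cite{MGK}.
Laptev, Read and Schimmer \cite{LRS} used monotone operator-valued
potentials to obtain Calogero-type bounds for Aharonov--Bohm operators.
The planar proof in \cite{TW} also rests on a unitary evolution and a
trace identity, but its evolution runs along the boundary curve.

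Section~\ref{sec:reduction} states the two trace inequalities and
separates the angular variable. Section~\ref{sec:proofs} deduces the main
theorems. The trace inequalities are proved in Sections~\ref{sec:nested}
and~\ref{sec:LT}. Section~\ref{sec:discussion} gives consequences and
describes what remains open.

\section{The trace inequalities and spectral reduction}\label{sec:reduction}

\subsection{Two one-dimensional estimates}

The \emph{index} of a quadratic form is the largest dimension of a
subspace on which it is negative definite. Let \(\mathcal K\) be a real
separable Hilbert space. Let \(Q(t)\), \(t\in\R\), be a bounded
measurable family of nonnegative compact operators on \(\mathcal K\),
vanishing outside a bounded interval. For \(\kappa>0\) and
\(f\in H^1(\R;\mathcal K)\), put
\begin{equation}\label{eq:E}
\mathcal E_\kappa[f]=\int_\R\Bigl(
\langle Q^{-1}(f'-\kappa f),f'-\kappa f\rangle-\langle Qf,f\rangle\Bigr)dt,
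\end{equation}
where
\(\langle Q^{-1}h,h\rangle=\sup_{\delta>0}\langle(Q+\delta)^{-1}h,h\rangle
\in[0,\infty]\). For \(a\ge0\), define
\[
\Phi_a(\kappa)=\sqrt{\kappa^2-a^2}-a\arccos(a/\kappa)\quad(\kappa>a),
\qquad \Phi_a(\kappa)=0\quad(\kappa\le a).
\]

\begin{theorem}[Semiclassical moment bounds]\label{thm:LT}
Let \(\kappa_1\ge\dots\ge\kappa_N>0\), and suppose that
\(\mathcal E_{\kappa_j}\) has index at least \(j\) for each \(j\). Then
\begin{equation}\label{eq:LTa}
\sum_j\Phi_a(\kappa_j)\le\frac14\int_\R\tr(Q-a)_+^2\,dt\qquad(a\ge0),
\end{equation}
and, for every \(p\ge2\),
\begin{equation}\label{eq:LTp}
\sum_j\kappa_j^{p-1}\le c_p\int_\R\tr Q^p\,dt,\qquad
c_p=\frac{p-1}{2\pi}\,B\Bigl(\frac{p-1}2,\frac32\Bigr).
\end{equation}
\end{theorem}

\begin{theorem}[Intervals with a common endpoint]\label{thm:nested}
Let \(C\ge0\) be a real symmetric \(n\times n\) matrix, and let
\(t_1,\dots,t_n>t_0\). Let \(\sigma_1\ge\dots\ge\sigma_N\ge0\). Suppose
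that for each \(j\) the form
\[
\int_\R\bigl(|u'|^2+\sigma_j^2|u|^2-e^{2t}\langle Cu,u\rangle\bigr)dt,
\qquad u\in\bigoplus_{i=1}^nH_0^1(t_0,t_i),
\]
has index at least \(j\), the components being extended by zero. Then
\[
\sum_j\Bigl(\sigma_j+\frac12\Bigr)
\le\frac14\sum_{i=1}^nC_{ii}\int_{t_0}^{t_i}e^{2t}\,dt.
\]
\end{theorem}

The constants fit Weyl's law exactly. The duplication formula for
\(\Gamma\) and Fubini's theorem give
\begin{equation}\label{eq:constants}
\frac{2c_p}{(p-1)!}=L_{0,p}|\mathbb S^{p-1}|,\qquad
\frac{L_{0,p}}{(2\pi)^q}\int_{\R^q}(k^2-|\xi|^2)_+^{p/2}\,d\xi=L_{0,d}k^d.
\end{equation}

\subsection{Separation of the angular variable}

Let \(m_\ell\) be the dimension of the space of spherical harmonics of
degree \(\ell\) on \(\mathbb S^{p-1}\), and let
\(\nu_\ell=\ell+(p-2)/2\). Let \(n:[0,\infty)\to\mathbb N_0\) be
nonincreasing and zero for large arguments. We call a list
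\(\sigma_1\ge\dots\ge\sigma_N\ge0\) \emph{admissible} for \(n\) if
\(n(\sigma_j)\ge j\) for all \(j\).

\begin{lemma}[Angular counting]\label{lem:angular}
Let
\begin{equation}\label{eq:sums}
\mathcal N=\sum_{\ell\ge0}m_\ell\,n(\nu_\ell),
\qquad\text{or, if }p=2,\qquad
\mathcal N=\sum_{m\in\mathbb Z}n(|m-\alpha|).
\end{equation}
There is an admissible list such that
\(\mathcal N\le\frac2{(p-1)!}\sum_j(\sigma_j+\frac12)^{p-1}\).
\end{lemma}

\begin{proof}
Let \(\sigma_j\) be the largest order occurring in the sum at which
\(n\ge j\), for those \(j\) for which there is one. Then \(\mathcal N\)
is the sum over \(j\) of the total multiplicity of the orders not
exceeding \(\sigma_j\). In the first case, the arithmetic--geometric mean
inequality gives
\[
\sum_{\ell\le L}m_\ell
=\frac2{(p-1)!}\Bigl(L+\frac{p-1}2\Bigr)\prod_{i=1}^{p-2}(L+i)
\le\frac2{(p-1)!}\Bigl(\nu_L+\frac12\Bigr)^{p-1}.
\]
In the second case, at most \(2\sigma+1\) integers satisfy
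\(|m-\alpha|\le\sigma\).
\end{proof}

For a domain of revolution with \(q\ge1\), put
\(\Sigma=\{(t,x):x\in\Omega_{e^t}\}\). This set is open, and
\begin{equation}\label{eq:volume}
|\Omega|=|\mathbb S^{p-1}|\int_\Sigma e^{pt}\,dt\,dx.
\end{equation}
Let \(n_k(\nu)\) be the index, on real functions
\(u\in C_c^\infty(\Sigma)\), of
\[
h_{k,\nu}[u]=\int_\Sigma\Bigl(|\partial_tu|^2+\nu^2|u|^2
+e^{2t}\bigl(|\nabla_xu|^2-k^2|u|^2\bigr)\Bigr)dt\,dx.
\]
For a normalized spherical harmonic \(\mathcal Y\) of degree \(\ell\),
the function \(\psi=|z|^{1-p/2}u(\log|z|,x)\mathcal Y(z/|z|)\) satisfies
\(\int(|\nabla\psi|^2-k^2|\psi|^2)=h_{k,\nu_\ell}[u]\). Different
harmonics are orthogonal for this form. Since the axis has codimension at
least two, such functions span a form core. Hence the number of Dirichlet
eigenvalues \emph{strictly} below \(k^2\) is the first sum in
\eqref{eq:sums}, with \(n=n_k\). In the same way, the second sum counts
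the eigenvalues of \(H_\alpha\) strictly below \(k^2\). We write
\(\mathcal N^<(k)\) for either count.

The function \(n_k\) is nonincreasing and vanishes for
\(\nu\ge k\sup_\Omega|z|\). It is finite, because \(n_k(0)\) counts
eigenvalues of the bounded domain in \(\R^{2+q}\) with the same sections.
Thus Lemma~\ref{lem:angular} applies.

\section{Proofs of the main theorems}\label{sec:proofs}

Lemma~\ref{lem:angular} does not distinguish the magnetic count from the
nonmagnetic one. We therefore prove Theorems~\ref{thm:main}
and~\ref{thm:magnetic} together, at the energy \(\Lambda=k^2\).

\subsection{Euclidean and hyperbolic shells}

Here \(p=d\). Put \(w(\varrho)=\varrho\) in the Euclidean case and
\(w(\varrho)=\sinh\varrho\) in the hyperbolic case, so that \(w'\ge1\).
Let \(n(\nu)\) count the Dirichlet eigenvalues not exceeding \(k^2\) of
\[
-\frac{d^2}{d\varrho^2}+\frac{\nu^2-1/4}{w^2}\qquad\text{on }(r,R).
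\]
By separation of variables, the inclusive count to be estimated is
\(\mathcal N\) in \eqref{eq:sums}. Take the list \((\sigma_j)\) from
Lemma~\ref{lem:angular}, and put \(\kappa_j=\sigma_j+\frac12\).

For \(v\in H^1(r,R)\) with \(v(R)=0\),
\begin{equation}\label{eq:robin}
\int_r^R\Bigl|v'-\frac{\kappa_j}wv\Bigr|^2d\varrho
=\int_r^R\Bigl(|v'|^2+\frac{\kappa_j^2-\kappa_jw'}{w^2}|v|^2\Bigr)d\varrho
+\frac{\kappa_j}{w(r)}|v(r)|^2 .
\end{equation}
Since \(\kappa_j^2-\kappa_jw'\le\sigma_j^2-\frac14\), the \(j\)th
eigenvalue of this form on \(H_0^1(r,R)\) is at most \(k^2\). Replacing
the Dirichlet condition at \(r\) by the Robin condition in
\eqref{eq:robin} strictly lowers every eigenvalue, by Sturm's theory. So
there is \(0<k_-<k\) such that, for every \(j\), the \(j\)th eigenvalue
of \eqref{eq:robin} is less than \(k_-^2\).

Introduce \(t\) by \(dt=d\varrho/w\). Let \(Q=k_-w\) on the image of
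\((r,R)\), and \(Q=0\) elsewhere. Let \(f=v\) on that interval, continued
by zero to the right and by a multiple of \(e^{\kappa_jt}\) to the left.
Then
\[
\mathcal E_{\kappa_j}[f]=\frac1{k_-}\int_r^R
\Bigl(\Bigl|v'-\frac{\kappa_j}wv\Bigr|^2-k_-^2|v|^2\Bigr)d\varrho,
\]
so \(\mathcal E_{\kappa_j}\) has index at least \(j\). By
\eqref{eq:LTp} and \eqref{eq:constants},
\[
\mathcal N\le L_{0,d}|\mathbb S^{d-1}|\,k_-^d\int_r^Rw^{d-1}\,d\varrho
=L_{0,d}|\Omega|k_-^d<L_{0,d}|\Omega|k^d.
\]
This settles type (A) and proves Theorem~\ref{thm:hyperbolic}.\qed

\subsection{Interval sections}

Let \(K_k\) be the Fourier multiplier \((k^2-|\xi|^2)_+^{1/2}\) on
\(L^2(\R^q)\). It preserves real functions. The bound
\(k^2\|v\|^2-\|\nabla v\|^2\le\|K_kv\|^2\) is immediate. On an interval,
we may discard the part of \(K_kv\) that lies outside.

\begin{lemma}[Localization]\label{lem:interval}
If \(I\subset\R\) is a bounded open interval and \(v\in C_c^\infty(I)\),
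then
\[
k^2\|v\|^2-\|v'\|^2\le\|\mathbf 1_IK_kv\|^2.
\]
\end{lemma}

\begin{proof}
Let \(J\) be the multiplier
\(\operatorname{sgn}(\xi)(\xi^2-k^2)_+^{1/2}\). Consider the branch of
\(\sqrt{\xi^2-k^2}\) that is analytic off \([-k,k]\) and asymptotic to
\(\xi\). Its boundary values from the upper and lower half-planes are the
symbols of \(J+iK_k\) and \(J-iK_k\). If \(x>\sup I\), then
\(e^{ix\xi}\hat v(\xi)\) decays rapidly in the closed upper half-plane,
and Cauchy's theorem gives \((J+iK_k)v(x)=0\). Likewise
\((J-iK_k)v(x)=0\) for \(x<\inf I\). Thus \(|K_kv|=|Jv|\) almost
everywhere outside \(I\), and
\[
\|\mathbf 1_IK_kv\|^2\ge\|K_kv\|^2-\|Jv\|^2=k^2\|v\|^2-\|v'\|^2.\qedhere
\]
\end{proof}

Let \(\Omega\) be of type (B), let \(\mathcal K=L^2(\R)\), and let
\(P_t\) be multiplication by the indicator of \(\Omega_{e^t}\). Take the
list \((\sigma_j)\) that Lemma~\ref{lem:angular} gives for \(n_k\).
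Choose \(j\)-dimensional subspaces of \(C_c^\infty(\Sigma)\) on which
\(h_{k,\sigma_j}\) is negative definite. On a bounded \(t\)-interval
containing their supports, put
\[
S(t)=e^{t/2}K_k^{1/2}P_t,\qquad Q(t)=S(t)S(t)^*,
\]
and let \(Q=0\) elsewhere.

For \(u\) in one of these subspaces, let \(f=e^{t/2}K_k^{1/2}u\). Both
\(u(t)\) and \(u'(t)\) lie in the range of \(P_t\). Therefore, with
\(\kappa=\nu+\frac12\),
\[
f'-\kappa f=S(u'-\nu u),\qquad
\langle Qf,f\rangle=e^{2t}\|P_tK_ku\|^2.
\]
Since \(S^*(SS^*+\delta)^{-1}S\le1\), Lemma~\ref{lem:interval} gives
\[
\mathcal E_\kappa[f]\le\int\bigl(\|u'-\nu u\|^2-e^{2t}\|P_tK_ku\|^2\bigr)dt
\le h_{k,\nu}[u].
\]
Hence \(\mathcal E_{\sigma_j+1/2}\) has index at least \(j\). The
operators \(SS^*\) and \(S^*S\) have the same nonzero eigenvalues, so
\eqref{eq:LTp} and \eqref{eq:constants} yield
\begin{equation}\label{eq:Bbound}
\mathcal N^<(k)\le L_{0,p}|\mathbb S^{p-1}|
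\int_\R e^{pt}\tr(P_tK_kP_t)^p\,dt.
\end{equation}

For \(k'>k\), the operator \(P_t(K_{k'}-K_k)P_t\) is nonnegative and has
trace \(|\Omega_{e^t}|(k'^2-k^2)/4\). So the right side of
\eqref{eq:Bbound} is continuous in \(k\), and it also bounds the
inclusive count.

Finally we use Berezin's argument \cite{Berezin}. For a nonempty section,
let \((e_i)\) be an orthonormal eigenbasis of \(P_tK_kP_t\) in the range
of \(P_t\). Jensen's inequality gives
\[
\tr(P_tK_kP_t)^p=\sum_i\langle K_ke_i,e_i\rangle^p
<\sum_i\langle K_k^pe_i,e_i\rangle
=\frac{|\Omega_{e^t}|}{2\pi}\int(k^2-\xi^2)_+^{p/2}\,d\xi.
\]
It is strict because \(K_k\) has no compactly supported eigenfunction.
Together with \eqref{eq:constants} and \eqref{eq:volume}, this settles
type (B).\qed

\subsection{Nested sections}

Let \(\Omega\) be of type (C), and let \(U\subset\R^q\) be a ball
containing all sections. There is \(0<\delta<k^2\) such that
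\[
\int(|\xi|^2-k^2)_+|\hat v|^2\,d\xi\ge2\delta\|v\|^2
\qquad(v\in H_0^1(U)),
\]
where the Fourier transform is unitary. Otherwise Rellich's theorem would
give a nonzero function that is compactly supported together with its
Fourier transform. Put \(k_\pm^2=k^2\pm\delta\) and \(K=K_{k_-}\). Since
\((k^2-|\xi|^2)_+-\delta\le(k_-^2-|\xi|^2)_+\), we obtain
\begin{equation}\label{eq:gain}
k_+^2\|v\|^2-\|\nabla v\|^2\le\|Kv\|^2\qquad(v\in H_0^1(U)).
\end{equation}

Take the list \((\sigma_j)\) that Lemma~\ref{lem:angular} gives for
\(n_{k_+}\). By \eqref{eq:gain}, the form
\begin{equation}\label{eq:relaxed}
\int\bigl(\|u'\|^2+\sigma_j^2\|u\|^2-e^{2t}\|Ku\|^2\bigr)dt
\end{equation}
is negative definite on a \(j\)-dimensional subspace of
\(C_c^\infty(\Sigma)\). All these subspaces are supported in one compact
set \(\Sigma_0\subset\Sigma\). Let \(t_0\) be the least value of \(t\) on
\(\Sigma_0\); then \(e^{t_0}>r\).

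Divide \(\R^q\) into congruent closed cubes of diameter less than the
distance from \(\Sigma_0\) to the complement of \(\Sigma\). Replace each
trial function by its averages in \(x\) over the cubes. As the mesh tends
to zero, the averages converge in \(H^1(\R;L^2(\R^q))\). Thus
\eqref{eq:relaxed} remains negative definite on the averaged subspaces
when the mesh is fine.

Let \(U_1,\dots,U_n\) be the cubes on which some average is not
identically zero. Put \(e_i=|U_i|^{-1/2}\mathbf 1_{U_i}\), and let
\(t_i>t_0\) be the largest \(t\) for which \(\{t\}\times U_i\) meets
\(\Sigma_0\). The coefficient of \(e_i\) in an averaged function belongs
to \(H_0^1(t_0,t_i)\). Moreover \(\{t_i\}\times U_i\subset\Sigma\), and
because the sections are nested,
\[
[t_0,t_i]\times U_i\subset\Sigma.
\]
Apply Theorem~\ref{thm:nested} with
\(C_{il}=\langle Ke_i,Ke_l\rangle\). Since
\(|\hat e_i|^2\le(2\pi)^{-q}|U_i|\), it gives
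\[
\mathcal N^<(k_+)\le2\sum_j\Bigl(\sigma_j+\frac12\Bigr)
\le\frac12\int_{\R^q}(k_-^2-|\xi|^2)_+\frac{d\xi}{(2\pi)^q}
\int_\Sigma e^{2t}\,dt\,dx
=L_{0,d}|\Omega|k_-^d.
\]
The left side bounds the inclusive count at \(k^2\), and \(k_-<k\). This
settles type (C) and completes the proofs of Theorems~\ref{thm:main}
and~\ref{thm:magnetic}.\qed

\section{The estimate for intervals with a common endpoint}\label{sec:nested}

We use two elementary facts here and in Section~\ref{sec:LT}. Suppose
that a family of forms has discrete eigenvalues depending continuously on
a real parameter, all positive when the parameter is large. Then the
index at a given parameter is at most the sum of the dimensions of the
kernels at larger parameters. Also, if an analytic matrix function has an
\(m\)-dimensional kernel at a point, its determinant vanishes there to
order at least \(m\).

\begin{proof}[Proof of Theorem~\ref{thm:nested}]
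Put \(T=\max t_i\), \(P(t)=\operatorname{diag}(\mathbf 1_{t<t_i})\) and
\(Q(t)=e^tC^{1/2}P(t)\). For \(\kappa\in\mathbb C\), let \((F,G)\) be the
matrix solution of
\begin{equation}\label{eq:ZS}
F'=\kappa F+QG,\qquad G'=-\kappa G-Q^*F,\qquad F(t_0)=1,\quad G(t_0)=0.
\end{equation}
Write \((X,Y)=e^{-\kappa(t-t_0)}(F,G)\). The function
\(D(\kappa)=\det X(T)\) is entire, and
\[
X(t)=1+\int_{t_0}^tQY\,ds,\qquad
Y(t)=-\int_{t_0}^te^{-2\kappa(t-s)}Q^*X\,ds.
\]
By Gronwall's inequality, \(D\) is bounded on \(\Re\kappa\ge0\). As
\(\kappa\to+\infty\), we have \(X\to1\) uniformly and
\(2\kappa Y\to-Q^*\) boundedly almost everywhere. Hence
\begin{equation}\label{eq:asym0}
D(\kappa)=1-\frac{\mathcal I}{2\kappa}+o(\kappa^{-1}),\qquad
\mathcal I=\int_{t_0}^T\tr QQ^*\,dt=\sum_iC_{ii}\int_{t_0}^{t_i}e^{2t}\,dt.
\end{equation}
For imaginary \(\kappa\), the system conserves \(F^*F+G^*G=1\), so
\(|D|\le1\) on the imaginary axis. If \(\kappa_1,\dots,\kappa_N\) are
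positive zeros of \(D\), repeated at most according to multiplicity, the
Phragm\'en--Lindel\"of principle gives
\(|D(\kappa)|\le\prod_j|(\kappa-\kappa_j)/(\kappa+\kappa_j)|\) in the
right half-plane. Comparison with \eqref{eq:asym0} yields
\(\sum_j\kappa_j\le\mathcal I/4\).

It remains to show that at least \(j\) zeros of \(D\) exceed
\(\sigma_j+\frac12\). For \(\nu\ge0\), consider the form
\[
\int_{t_0}^T\bigl(|u'-\nu u|^2-e^{2t}\langle Cu,u\rangle\bigr)dt
\]
on those \(u\in H^1((t_0,T);\R^n)\) with \(u_i=0\) on \([t_i,T]\). It
equals the form in the theorem, with \(\nu\) in place of \(\sigma_j\),
plus \(\nu|u(t_0)|^2\). So it is positive for large \(\nu\), and its index
at \(\nu=\sigma_j\) is at least \(j\).

Let \(u\) belong to its kernel. On \((t_0,t_i)\), the function
\(h_i=u_i'-\nu u_i\) satisfies \(h_i'=-\nu h_i-e^{2t}(Cu)_i\) and
\(h_i(t_0)=0\). Continue it beyond \(t_i\) by \(h_i'=-\nu h_i\). Then
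\[
u'=\nu u+Ph,\qquad h'=-\nu h-e^{2t}PCu\qquad\text{on }(t_0,T).
\]
Consequently \(f=e^{t/2}C^{1/2}u\) and \(g=e^{-t/2}h\) solve the
differential equations in \eqref{eq:ZS} with \(\kappa=\nu+\frac12\), and
\(g(t_0)=0=f(T)\). Thus \(f(t_0)\in\ker F(T)\). If \(f(t_0)=0\), then
\(h=0\), so \(u'=\nu u\); since \(u(T)=0\), this forces \(u=0\). The
kernel of the form therefore embeds in \(\ker F(T)\). The two facts above
complete the proof.
\end{proof}

\section{The semiclassical moment bounds}\label{sec:LT}

We prove Theorem~\ref{thm:LT}. The main task is \eqref{eq:LTa} for
\(a>0\), and we may assume that its right side is finite. The case
\(a=0\) follows by letting \(a\downarrow0\).

\subsection{Reduction to a determinant}

Put \(V=(Q-a)_+\). Replacing \(Q\) by \(a+V=\max(Q,a)\) on the whole line
can only lower \(\mathcal E_\kappa\), and makes \(Q^{-1}\) bounded. Next
compress \(V\) and the trial functions by finite-rank projections tending
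strongly to the identity, and then mollify \(V\) in \(t\). Neither
operation increases \(\int\tr V^2\). By dominated convergence, both
preserve negativity on the finitely many finite-dimensional trial spaces
once the approximation is close enough. After a translation we may
therefore assume that
\[
\mathcal K=\R^n,\qquad Q=a+V,\qquad V\ge0\text{ is smooth and compactly
supported in }(0,T).
\]
Put \(I_1=\int\tr V\,dt\) and \(I_2=\int\tr V^2\,dt\).

For \(\kappa\) in the closed first quadrant, let
\(\zeta=\sqrt{\kappa^2-a^2}\) lie in the same quadrant, and put
\[
\beta=\frac a{\kappa+\zeta}=\frac{\kappa-\zeta}a.
\]
Then \(|\beta|\le1\) and \(\Im\beta\le0\). Let \((F,G)\) be the matrix
solution of
\begin{equation}\label{eq:ZSa}
F'=\kappa F+QG,\qquad G'=-\kappa G-QF,\qquad F(0)=1,\quad G(0)=-\beta.
\end{equation}
For \(\zeta\ne0\), define
\begin{equation}\label{eq:XY}
X=e^{-\zeta t}\,\frac{F+\beta G}{1-\beta^2},\qquad
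Y=e^{-\zeta t}\,\frac{G+\beta F}{1-\beta^2},\qquad D(\zeta)=\det X(T).
\end{equation}
The identities \((1+\beta^2)/(1-\beta^2)=\kappa/\zeta\) and
\(2\beta/(1-\beta^2)=a/\zeta\) show that \(X\) and \(Z=\kappa Y\) satisfy
\begin{equation}\label{eq:XZ}
X'=\frac1\zeta V(Z-aX),\qquad
Z'=-2\zeta Z+\frac1\zeta V\bigl(aZ-(\zeta^2+a^2)X\bigr),
\end{equation}
with \(X(0)=1\) and \(Z(0)=0\). Hence \(D\) extends analytically to
\(\mathbb C\setminus\{0\}\), and
\(D(\bar\zeta)=\overline{D(\zeta)}\). By \eqref{eq:XY} and
\(1-\beta^2=2\zeta\beta/a\), it has at most a pole at the origin.

\begin{lemma}[Positive zeros]\label{lem:zeros}
If \(\kappa_j>a\), then at least \(j\) real zeros of \(D\), counted with
multiplicity, exceed \(\sqrt{\kappa_j^2-a^2}\).
\end{lemma}

\begin{proof}
Let \(\kappa>a\). The identity
\(|f'-\kappa f|^2-a^2|f|^2=|f'\mp\zeta f|^2-(\kappa\mp\zeta)(|f|^2)'\),
used on the two half-lines outside \((0,T)\), gives
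\[
\mathcal E_\kappa[f]\ge
\int_0^T\Bigl(\langle Q^{-1}(f'-\kappa f),f'-\kappa f\rangle
-\langle Qf,f\rangle\Bigr)dt-\beta|f(0)|^2+\beta^{-1}|f(T)|^2.
\]
The right side is a form on \(H^1((0,T);\R^n)\) with discrete
eigenvalues, continuous in \(\kappa\). Its index at \(\kappa_j\) is at
least \(j\). It is positive when \(\kappa>M=\sup\|Q\|\): use
\(Q^{-1}\ge M^{-1}\), expand \(|f'-\kappa f|^2\), and note that
\(\beta\le\kappa/M\le\beta^{-1}\).

A function \(f\) lies in its kernel exactly when \(f\) and
\(g=Q^{-1}(f'-\kappa f)\) solve the equations in \eqref{eq:ZSa} with
\(g(0)=-\beta f(0)\) and \(f(T)+\beta g(T)=0\). So the kernel is
isomorphic to \(\ker X(T)\). Now apply the two facts from
Section~\ref{sec:nested}.
\end{proof}

\subsection{The first trace formula}

Let \(\zeta=i\xi\), with \(\xi\ne0\) real. By \eqref{eq:XZ},
\((Z^*Z)'=(a^2-\xi^2)(X^*X)'\), and hence
\[
Z^*Z=(a^2-\xi^2)(X^*X-1).
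\]
Thus the even function \(\phi(\xi)=\log|D(i\xi)|\) satisfies
\begin{equation}\label{eq:sign}
\phi(\xi)\ge0\quad(0<|\xi|<a),\qquad\phi(\xi)\le0\quad(|\xi|>a).
\end{equation}
In particular \(\phi(\pm a)=0\), and \(\phi\) is smooth near every point
of \((0,a]\).

Now let \(|\zeta|\to\infty\) with \(\Re\zeta\ge0\). By \eqref{eq:XZ},
\[
\frac{Z(t)}\zeta=\int_0^te^{-2\zeta(t-s)}\,V
\Bigl(\frac a\zeta\cdot\frac Z\zeta-\Bigl(1+\frac{a^2}{\zeta^2}\Bigr)X\Bigr)ds.
\]
Gronwall's inequality bounds \(X\) and \(Z/\zeta\), and therefore \(X'\).
One integration by parts gives \(Z=O(1)\), so \(X'=O(\zeta^{-1})\). A
second gives \(Z=-V/2+O(\zeta^{-1})\). Consequently, uniformly in \(t\),
\begin{equation}\label{eq:asym}
X=1-\frac1\zeta\int_0^t\Bigl(aV+\frac{V^2}2\Bigr)ds+O(\zeta^{-2}),\qquad
D=1-\frac{aI_1+I_2/2}\zeta+O(\zeta^{-2}).
\end{equation}

It follows that \(D\) has finitely many zeros in the closed right
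half-plane. The function \(\phi\) is \(O(\xi^{-2})\) at infinity and has
finitely many logarithmic singularities. Let \(\zeta_l\) be the zeros in
the open half-plane, with multiplicity. The Poisson--Jensen formula reads
\begin{equation}\label{eq:factor}
D(\zeta)=\prod_l\frac{\zeta-\zeta_l}{\zeta+\bar\zeta_l}\,
\exp\Bigl(\frac1\pi\int_\R\frac{\phi(\xi)}{\zeta-i\xi}\,d\xi\Bigr)
\qquad(\Re\zeta>0).
\end{equation}
Letting \(\zeta\to+\infty\) and comparing with \eqref{eq:asym}, we find
\begin{equation}\label{eq:trace1}
aI_1+\frac{I_2}2=2\sum_l\Re\zeta_l-\frac1\pi\int_\R\phi(\xi)\,d\xi.
\end{equation}

\subsection{The second trace formula}

At \(\kappa=0\), that is, at \(\zeta=ia\), we have \(X'=iVX\) and
\(D=e^{iI_1}\). This determines \(I_1\) only modulo \(2\pi\). The next
lemma shows that the ambiguity has a favorable sign.

\begin{lemma}[Phase inequality]\label{lem:phase}
We have
\begin{equation}\label{eq:trace2}
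I_1\le2\sum_{\zeta_l\in\R}\arctan\frac{\zeta_l}a
+\frac a\pi\int_\R\frac{\phi(\xi)}{\xi^2-a^2}\,d\xi.
\end{equation}
\end{lemma}

\begin{proof}
Let \(\gamma\) be the path in the \(\kappa\)-plane that runs from
\(+\infty\) to \(0\) along the real axis, passing above \(a\) and above
the real zeros of \(D\) on small semicircles. Take the semicircles so
small that they meet no zero and enclose no nonreal zero. By
\eqref{eq:sign}, \(D\) does not vanish for \(0\le\kappa<a\). Let
\(\Theta\) be the increment of \(\arg D\) along \(\gamma\).

We first bound \(\Theta\) from above, using \eqref{eq:factor}. In the
\(\zeta\)-plane the path runs from \(+\infty\) towards \(0\), and then up
the imaginary axis to \(ia\). A real zero contributes
\(2\arctan(\zeta_l/a)\). The factors of a conjugate pair of nonreal zeros
have a positive product on the real axis, and their arguments decrease as
\(\zeta\) moves up the imaginary axis. So such a pair contributes at most
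zero. Since \(\phi\) is even and \(\phi(a)=0\), the exponential
contributes
\[
\frac1\pi\int_\R\frac{\phi(\xi)}{\xi-a}\,d\xi
=\frac a\pi\int_\R\frac{\phi(\xi)}{\xi^2-a^2}\,d\xi.
\]
Thus \(\Theta\) is at most the right side of \eqref{eq:trace2}.

It remains to prove \(\Theta\ge I_1\). For \(\varepsilon>0\), put
\(\beta_\varepsilon=\beta-i\varepsilon\). The number
\(1-\beta\beta_\varepsilon=1-\beta^2+i\varepsilon\beta\) is nonzero: its
real part is positive unless \(\beta=\pm1\), and then it equals
\(\pm i\varepsilon\). Define
\[
D_\varepsilon(t,\kappa)
=\det\Bigl(e^{-\zeta t}\,\frac{F+\beta_\varepsilon G}{1-\beta\beta_\varepsilon}\Bigr)
=\det\Bigl(X-\frac{i\varepsilon}{1-\beta\beta_\varepsilon}Y\Bigr).
\]
The first expression shows that \(D_\varepsilon\) is continuous for
\(\kappa\) in the closed quadrant and analytic inside it.

For real \(\kappa\ge0\), the function \(D_\varepsilon\) has no zeros.
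Indeed, \((F^*G)'\) is Hermitian, so for every vector \(v\),
\[
\Im(v^*F^*Gv)=-(\Im\beta)|v|^2\ge0.
\]
If \(Fv=-\beta_\varepsilon Gv\), the left side equals
\((\Im\beta-\varepsilon)|Gv|^2\). This forces \(Gv=Fv=0\), and hence
\(v=0\).

So \(D_\varepsilon\) is a continuous nonvanishing function on the
rectangle \([0,T]\times[0,\infty]\). It equals \(1\) on the side \(t=0\),
and also on the side \(\kappa=\infty\), by the estimates leading to
\eqref{eq:asym}. On the side \(\kappa=0\) we have \(\beta=-i\), \(G=iF\)
and \(F'=iQF\), whence
\[
D_\varepsilon(t,0)=\exp\Bigl(i\int_0^t\tr V\,ds\Bigr).
\]
Therefore the argument of \(D_\varepsilon(T,\cdot)\) increases by exactly
\(I_1\) along the real axis from \(+\infty\) to \(0\).

As \(\varepsilon\to0\), the ratio \(D_\varepsilon(T,\cdot)/D\) tends to
\(1\) uniformly on \(\gamma\), and it equals \(1\) at both ends. For small
\(\varepsilon\), the increment of \(\arg D_\varepsilon(T,\cdot)\) along
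\(\gamma\) is thus \(\Theta\). The semicircles are traversed
counterclockwise. By the argument principle, \(\Theta-I_1\) is \(2\pi\)
times the number of zeros of \(D_\varepsilon(T,\cdot)\) in the
half-disks, and this is nonnegative.
\end{proof}

\subsection{Completion of the proof}

Subtract \(a\) times \eqref{eq:trace2} from \eqref{eq:trace1}, and
discard the nonreal zeros:
\[
\frac{I_2}2\ge2\sum_{\zeta_l\in\R}
\Bigl(\zeta_l-a\arctan\frac{\zeta_l}a\Bigr)
-\frac1\pi\int_\R\frac{\xi^2\phi(\xi)}{\xi^2-a^2}\,d\xi.
\]
By \eqref{eq:sign}, the last integral is nonpositive. The function
\(\zeta-a\arctan(\zeta/a)\) is nonnegative and increasing for
\(\zeta\ge0\), and equals \(\Phi_a(\kappa)\) at
\(\zeta=\sqrt{\kappa^2-a^2}\). Lemma~\ref{lem:zeros} now gives
\eqref{eq:LTa}.

Since \(c_2=1/4\), the case \(a=0\) is \eqref{eq:LTp} for \(p=2\). For
\(p>2\), integrate \eqref{eq:LTa} against \(a^{p-3}\,da\). From
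\(\partial_\kappa\Phi_a=\sqrt{\kappa^2-a^2}/\kappa\) we obtain
\[
\int_0^\infty\Phi_a(\kappa)a^{p-3}\,da
=\frac{B(\frac{p-2}2,\frac32)}{2(p-1)}\,\kappa^{p-1},
\qquad
\int_0^\infty(s-a)_+^2a^{p-3}\,da=\frac{2s^p}{p(p-1)(p-2)}.
\]
The identity
\[
B\Bigl(\frac{p-2}2,\frac32\Bigr)B\Bigl(\frac{p-1}2,\frac32\Bigr)
=\frac{2\pi}{p(p-1)(p-2)}
\]
turns the result into \eqref{eq:LTp}. This proves
Theorem~\ref{thm:LT}.\qed

\section{Consequences and discussion}\label{sec:discussion}

\subsection{Solids of revolution}

\begin{corollary}\label{cor:convex}
Let \(d\ge3\). The strict inequality \eqref{eq:main} holds for
\begin{itemize}
\item[(i)] every nonempty bounded open set
\(\{(z,x)\in\R^p\times\R^{d-p}:|z|<R(x)\}\) with \(2\le p\le d\);
\item[(ii)] every bounded convex domain invariant under the rotations of
a two-dimensional plane, and in particular every ellipsoid with two equal
axes.
\end{itemize}
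\end{corollary}

\begin{proof}
In (i), write \(z=(z',z'')\) with \(z'\in\R^2\), and regard \((z'',x)\)
as the axial variable. The sections decrease as \(|z'|\) increases. In
(ii), if \((z,x)\in\Omega\), then \((-z,x)\in\Omega\), so
\((sz,x)\in\Omega\) for \(0\le s\le1\). In both cases the domain is of
type (C) with \(r=0\).
\end{proof}

By \cite[Theorem~2.8]{Laptev}, the inequality \eqref{eq:polya} also holds
for the product of any domain in Theorem~\ref{thm:main} with a bounded
open set.

\subsection{Arbitrary sections}

The natural goal is \eqref{eq:polya} for every domain of revolution, with
no condition on the sections. We have not proved this. For example, an
eccentric spherical shell is of none of our three types, and the
conjecture for general domains remains open.

The hypotheses on the sections enter at two points. In type (B),
Lemma~\ref{lem:interval} needs every exterior point to lie on one side of
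the whole section. In type (C), nesting lets us replace the Dirichlet
condition by a Robin condition at a single common endpoint \(t_0\). An
extension of Theorem~\ref{thm:nested} to intervals with different left
endpoints would, by the same discretization, give \eqref{eq:polya} for
all domains of revolution in all dimensions. We do not know whether that
extension holds.

\end{document}
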